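# Weighted L² estimates beyond the dispersive threshold, and the dimension of Schrödinger divergence sets in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a weighted $L^2$ Fourier extension estimate for $\alpha$-dimensional weights in $\mathbb R^{n+1}$, $n\ge2$, with loss $R^{(2\alpha-n)/3+\varepsilon}$. On an interval of $\alpha$ in every dimension, this improves the bounds of Mattila and Du–Zhang. It is sharp for the paraboloid in $\mathbb R^3$ when $1\le\alpha\le2$, the only range that was open there. As a consequence, the maximal Hausdorff dimension of the Schrödinger divergence set for data in $H^s(\mathbb R^2)$ is $4-6s$ for $1/3\le s\le1/2$. The main new tool is an incidence theorem for tubes in $\mathbb R^{n+1}$.

## 1. Introduction

Let $\Sigma\subset\mathbb R^{n+1}$ be a compact smooth hypersurface, possibly with boundary, with definite second fundamental form. Examples are the sphere, the truncated paraboloid $\mathbb P^n$, and the graph of $|\xi|^a$, $a>1$, over an annulus. Write $E_\Sigma f(z)=\int_\Sigma e^{iz\cdot\xi}f\,d\sigma$. Consider measures $\nu$ with
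$$\nu(B(z,r))\le r^\alpha\qquad(z\in\mathbb R^{n+1},\ r\ge1).\tag{1}$$
The problem is to find the least $\lambda$ such that, for all such $\nu$, all $R\ge1$ and all $\varepsilon>0$,
$$\int_{B_R}|E_\Sigma f|^2\,d\nu\le C_\varepsilon R^{\lambda+\varepsilon}\|f\|_2^2.\tag{2}$$

Koh and Seo [KS] derive well-posedness for higher-order Schrödinger equations from a loss-free estimate of this kind. Their weights have Morrey–Campanato index $\kappa\ge(n+2)/2$ on space-time cubes, so they satisfy (1) with $\alpha=n+1-\kappa\le n/2$. The threshold $n/2$ is the decay rate of the dispersive kernel. We study what happens beyond it.

### Previous results

By duality, (2) is a form of Mattila's problem. That problem asks for the supremum $\beta(\alpha,\Sigma)$ of the exponents $\beta$ such that
$$\int_\Sigma|\hat\mu(R\xi)|^2d\sigma(\xi)\lesssim R^{-\beta}\|\mu\|$$
for all measures $\mu$ on the unit ball with $\mu(B(z,r))\le r^\alpha$ for all $z$ and $r>0$.

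Mattila [M] and Wolff [W2] solved the case $n=1$. For $n\ge2$ and $\alpha\ge n/2$, the best exponent known to me is
$$\lambda=\min\Big\{\alpha-\frac n2,\ \frac{\alpha}{n+1}\Big\}.\tag{3}$$
The first bound is Mattila's, from 1987. The second is due to Du and Zhang [DZ], following [DGL, D+] for $n=2$. Du [D] showed that it is sharp for the paraboloid when $\alpha\ge n$. For $n/2<\alpha<n$ the sharp exponent was not known in any dimension. See [H] for the equivalence with Schrödinger maximal estimates.

### New results

**Theorem 1.** *Let $n\ge2$ and $\alpha\ge n/2$. Then (2) holds with*
$$\lambda=\frac{2\alpha-n}{3}.$$
*For $\Sigma=\mathbb P^2$ and $1\le\alpha\le2$, this exponent is optimal.*

This is strictly better than (3) for $\frac n2<\alpha<\frac{n(n+1)}{2n-1}$.

**Corollary 2.** *For $n\ge2$ and $n/2\le\alpha\le n+1$, we have $\beta(\alpha,\Sigma)\ge(\alpha+n)/3$. Moreover,*
$$\beta(\alpha,\mathbb P^2)=\begin{cases}\alpha,&0<\alpha\le1,\\ (\alpha+2)/3,&1\le\alpha\le2,\\ 2\alpha/3,&2\le\alpha\le3.\end{cases}$$

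The lower bound in the middle line is the new part of this formula.

Sjögren–Sjölin [SS] and Barceló–Bennett–Carbery–Rogers [BBCR] refined Carleson's convergence problem by asking for
$$\alpha_{n,a}(s)=\sup_{f\in H^s(\mathbb R^n)}\dim_H\{x: e^{it(-\Delta)^{a/2}}f(x)\not\to f(x)\text{ as }t\to0\}.$$
As usual, the functions are defined pointwise by frequency truncation.

**Corollary 3.** *For $n\ge2$, $a>1$ and $s\le n/4$, we have $\alpha_{n,a}(s)\le2n-6s$. Moreover,*
$$\alpha_{2,2}(s)=4-6s\qquad(1/3\le s\le1/2).$$

The previous upper bound in this range was $3-3s$ [DZ]. The lower bound is due to Lucà–Rogers [LR] and Lucà–Ponce-Vanegas [LP]. The values for $s\le1/3$ and $s\ge1/2$ were already known, so this completes the planar problem. I do not claim sharpness for the sphere or for $n\ge3$.

### Method

We use two deep results, both planar: the Furstenberg set estimate of Ren and Wang [RW] and decoupling for curves [BD]. Wang and Wu [WW] combined Furstenberg estimates with decoupling in the restriction problem.

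From a counterexample to Theorem 1 we build a random point on a random tube, by an iteration modelled on [DZ]. Conservation of mass spreads the point along the tube. Decoupling prevents the directions through the point from concentrating on line segments. Theorem 4 below shows that these properties force more points than (1) allows.

## 2. Entropy conventions and the incidence theorem

In Sections 2–4 we work with a sequence of finite probability spaces and scales $\delta\to0$, and suppress the index. We write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$, uniformly on the sample space. Discrete random variables take at most $\delta^{-O(1)}$ values.

Call a variable $A$ *flat*, with entropy $H(A)=h$, if it takes $\lessapprox\delta^{-h}$ values, each with probability $\lessapprox\delta^h$. Then $h$ is the limit of its Shannon entropy divided by $\log(1/\delta)$. So when all tuples are flat, $H(A|B)$ and $I(A;B|C)$ obey the chain rule and the Shannon inequalities.

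We say that $B$ *determines* $A$ if $H(A|B)=0$. This holds if each value of $B$ allows $\lessapprox1$ values of $A$. For a random vector with $|w|\lessapprox1$, let $[w]_y$ be the grid cube of side $\delta^y$ containing $w$.

We use four operations.

* **Refinement.** Pass to a subsequence and condition on events of probability $\gtrapprox1$. This preserves flatness and entropies. By dyadic pigeonholing and a diagonal argument, any countable family becomes flat after a refinement. Flatness at rational scales $y$ gives flatness at all scales, and entropies are Lipschitz in $y$. Whenever we introduce new variables, we refine so that all finite tuples are flat.

* **Conditioning on $C$.** Fix a typical value of $C$. By Markov's inequality, it has probability $\gtrapprox\delta^{H(C)}$ and allows $\lessapprox\delta^{-H(A|C)}$ values of each variable $A$ under consideration. Then $A$ is flat with entropy $H(A|C)$.

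* **Copying $A$ over $B$.** Discard the values of $B$ with less than half the average probability. Sample $A'$ from the law of $A$ given $B$, independently of everything else. Then $(A',B)$ has the same entropies as $(A,B)$. For every earlier variable $D$, the atoms of $(A',D,B)$ have probability $\lessapprox\delta^{H(A,B)+H(D,B)-H(B)}$. So $I(A';D|B)=0$, also after refinement.

* **Separation.** Suppose $H([w]_y|B)>0$ for all $y>0$, and $w'$ is a function of $B$. Then $\mathbb P(|w-w'|\le\delta^y)\to0$ for each $y>0$. After refinement, $|w-w'|\gtrapprox1$.

A *configuration in dimension $n$* is a pair of variables $(Z,T)$ with the following data. A point $(x,t)\in\mathbb R^n\times\mathbb R$ is a function of $Z$, a line $\ell=(p,v)\in\mathbb R^n\times\mathbb R^n$ is a function of $T$, and
$$|t|,|\ell|\lessapprox1,\qquad|x-p-tv|\lessapprox\delta.$$
Given $Z$, the variables $[v]_y$ and $[\ell]_y$ determine each other for $y\le1$.

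For $\lambda\in(0,1]$ and $g\in\mathbb R$, consider three conditions.

* **(F)** $H([t]_y|T)\ge\lambda y$ for $0\le y\le1$.
* **(L)** $H([\ell]_y)\ge\lambda y$ for $0\le y\le1$.
* **(S$_g$)** For every $z$, every $\rho\ge\delta$, and every $\delta$-neighbourhood $S\subset\mathbb R^n$ of a segment of length $\rho$,
$$\mathbb P(Z=z,\ v\in S)\lessapprox\delta^{H(Z)+g}(\rho/\delta)^{1-\lambda}.$$

**Theorem 4.** *In every dimension $n\ge1$, conditions (F), (L) and (S$_g$) imply $I(Z;T)\ge g+\lambda$.*

Roughly, suppose each tube carries $D$ suitably spread points. Suppose also that each point lies on $\delta^{-g}$ tubes, whose directions are at most $(1-\lambda)$-dimensional on every segment. Then there are $\gtrapprox D\delta^{-g-\lambda}$ points.

If $T$ determines $C$, conditioning on $C$ preserves (F) and turns (S$_g$) into (S$_{g-H(C|Z)}$). If $C$ includes $[\ell]_y$ with $y<1$, we may then *zoom in*: subtract the central line of that cube and multiply $x$ and $\ell$ by $\delta^{-y}$. This gives a configuration at scale $\delta^{1-y}$ and leaves the ratio $\rho/\delta$ unchanged. We always express conclusions in the original unit $\log(1/\delta)$.

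Call a configuration *broad* if $H([v]_y|Z)>0$ for all $y>0$.

**Lemma 5.**

(a) *If $H([t]_u|T)>0$ for all $u>0$, then for $y\le1$,*
$$I(Z;[\ell]_y)\ge\tfrac12H([\ell]_y)\ge H([\ell]_y|Z).$$

(b) *A broad configuration satisfying (F) satisfies (L).*

*Proof.* (a) Let $C=[\ell]_y$, and let $Z^*$ be a copy of $Z$ over $C$. By separation, $|t-t^*|\gtrapprox1$, so $(Z,Z^*)$ determines $C$. Hence
$$H(C|Z)=I(C;Z^*|Z)\le I(C;Z^*)=I(C;Z).$$
The two ends sum to $H(C)$.

(b) Let $T'$ be a copy of $T$ over $Z$. Then $|v-v'|\gtrapprox1$ and $|p-p'+t(v-v')|\lessapprox\delta$. So $([\ell]_y,T')$ determines $[t]_y$, and $H([\ell]_y)\ge H([t]_y|T')\ge\lambda y$. ∎

## 3. Planar estimates

A set $A$ of $\delta$-squares is a $(\delta,\sigma,C)$-set if $|A\cap B_r|\le Cr^\sigma|A|$ for all balls of radius $r\in[\delta,1]$. The same definition applies to $\delta$-tubes through their slopes and intercepts. Put
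$$\Psi(\sigma)=\min\{\sigma,\ (\sigma+\lambda)/2,\ 1\}.$$

**Theorem (Ren–Wang [RW, Theorem 4.1], dual form).** *Given $\lambda\in(0,1]$, $\sigma\in(0,2]$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a set of $\delta$-squares in the unit square. Suppose each tube in a $(\delta,\sigma,\delta^{-\eta})$-set of $\delta$-tubes meets all squares of some $(\delta,\lambda,\delta^{-\eta})$-subset of $\mathcal P$ of cardinality $\sim M$. Then $|\mathcal P|\gtrsim\delta^{-\Psi(\sigma)+\varepsilon}M$.*

The next lemma is a multiscale form of this theorem, in the spirit of [DW, WW].

**Lemma 6.** *Let $n=1$ and assume (F). Let $\varphi(y)=H([\ell]_y)$, and let $\check\varphi$ be its greatest convex minorant on $[0,1]$.*

(a) *If $\varphi(y)\ge\sigma y$ on $[0,1]$, then $I(Z;[\ell]_1)\ge\Psi(\sigma)$.*

(b) *If $y_1<y_2$ are contact points of $\varphi$ and $\check\varphi$, then $I(Z;[\ell]_{y_2}|[\ell]_{y_1})\ge\int_{y_1}^{y_2}\Psi(\check\varphi')$.*

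(c) *If $\varphi(y)\ge\lambda y-\Delta$ on $[0,1]$, then $I(Z;T)\ge\lambda-\Delta$.*

(d) *Theorem 4 holds for $n=1$.*

*Proof.* (a) Put $P=[(x,t)]_1$ and $L=[\ell]_1$. After refining, translating, and rescaling by factors $\delta^{o(1)}$, we may assume that all coordinates lie in $[0,1]$ and that the square $P$ meets the tube $L$. Discard the values of $(P,L)$, and then those of $L$, with less than half the average probability. Both variables are now uniform up to factors $\delta^{o(1)}$.

The values of $L$ form a $(\delta,\sigma,\delta^{-o(1)})$-set. By (F), the values of $P$ compatible with a given $L$ form a $(\delta,\lambda,\delta^{-o(1)})$-set, of cardinality $\delta^{-H(P|L)+o(1)}$. Pigeonhole this cardinality and apply the Ren–Wang theorem. This gives $H(P)\ge\Psi(\sigma)+H(P|L)$, and $I(Z;L)\ge I(P;L)$.

(b) Let $u<u'$ be contact points. Zoom in on $[\ell]_u$ and apply (a) at scale $\delta^{u'-u}$ to get
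$$I(Z;[\ell]_{u'}|[\ell]_u)\ge(u'-u)\Psi(\check\varphi'(u+)).$$
Partition $[y_1,y_2]$ by finitely many contact points so that $\check\varphi'$ varies by at most $\varepsilon$ inside each piece. Sum by the chain rule and let $\varepsilon\to0$.

(c) Let $y_0$ minimize $\varphi(y)-\lambda y$. The slopes of $\check\varphi$ are at most $\lambda$ before $y_0$ and at least $\lambda$ after it. By (b), $I(Z;T)\ge\varphi(y_0)+\lambda(1-y_0)\ge\lambda-\Delta$.

(d) Let $y_0$ minimize $\varphi(y)-(2-\lambda)y$, and put $C=[\ell]_{y_0}$. By (L), the slopes of $\check\varphi$ lie in $[\lambda,2-\lambda]$ before $y_0$. They are at least $2-\lambda$ after it. Hence
$$2I(Z;C)\ge H(C)+\lambda y_0,\qquad I(Z;T|C)\ge1-y_0.$$
The first inequality says that $I(Z;C)\ge H(C|Z)+\lambda y_0$. By (S$_g$), $H(C|Z)\ge g-(1-\lambda)(1-y_0)$. Adding gives $I(Z;T)\ge g+\lambda$. ∎

We also need a version of the radial projection theorem of Orponen, Shmerkin and Wang [OSW]. The proof uses their bootstrapping idea.

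**Lemma 7.** *Let $I(T;T')=0$. Let $w,w'\in\mathbb R^2$ be functions of $T,T'$ respectively, with $|w|,|w'|\lessapprox1$ and $|w_1-w_1'|\gtrapprox1$. Put $\theta=(w_2-w_2')/(w_1-w_1')$. Let $0\le\sigma\le1$, and suppose that for $0<y\le Y$,*
$$H([w]_y)\ge\sigma y,\qquad H([w']_y)\ge\sigma y,\qquad H([\theta]_y)>0.$$
*Then $H([\theta]_y|T')\ge\sigma y$ for $0<y\le Y$.*

*Proof.* Assume $\sigma>0$. Put $\omega(y)=H([\theta]_y|T)$ and $\omega'(y)=H([\theta]_y|T')$. The variable $\Gamma_y=[(w_2-\theta w_1,\theta)]_y$ records the line through $w$ and $w'$. By independence,
$$I(\Gamma_y;T)\le H(\Gamma_y|T')=\omega'(y),$$
and symmetrically. In particular $H([\theta]_y)\le\omega(y)+\omega'(y)$. So one of the nondecreasing functions $\omega,\omega'$ is positive on $(0,Y]$.

The pair $(\Gamma_y,T)$ is a configuration in dimension 1 at scale $\delta^y$, with time $\theta$ and line $(w_2,-w_1)$. If $\omega$ is positive, Lemma 5(a) gives $\omega'(y)\ge\sigma y/2$. By symmetry, both functions are at least $\sigma y/2$.

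If both are at least $\gamma y$ on $(0,Y]$, with $0<\gamma\le\sigma$, then Lemma 6(a) with $\gamma$ in place of $\lambda$ shows that both are at least $(\gamma+\sigma)y/2$. Iterate. ∎

## 4. Proof of Theorem 4

Fix $\lambda$, let $n\ge2$, and assume the theorem in dimension $n-1$. Let $d$ be the supremum of $g+\lambda-I(Z;T)$ over all $g$ and all configurations in dimension $n$ satisfying (F), (L) and (S$_g$). It is finite, because (S$_g$) gives $g\le H([v]_1|Z)\le n$. Suppose $d>0$.

The supremum is attained. Indeed, replacing $Z,T$ by $[(x,t)]_1,[\ell]_1$ preserves the hypotheses and does not increase $I(Z;T)$. For (S$_g$), sum over the values of $Z$ in a typical cube. All entropies are then bounded in terms of $n$. Take configurations approaching the supremum, and select from the $k$th a term so far out that its bounds hold with factors $\delta^{-1/k}$. A subsequence of these terms attains $d$. Call such a configuration *extremal*.

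### Step 1. A consequence of extremality

Let $(Z,T)$ be extremal and $y\in[0,1]$. Let $C$ be a function of $T$ that includes $[\ell]_y$, and suppose $H([v]_u|Z,C)>0$ for all $u\in(y,1]$. We claim that
$$I(Z;C)-H(C|Z)\le(\lambda-d)y.\tag{4}$$

If $y<1$, condition on $C$ and zoom in. The result is broad, so it satisfies (L) by Lemma 5(b). The definition of $d$ gives
$$I(Z;T|C)\ge g-H(C|Z)+(\lambda-d)(1-y).$$
This also holds for $y=1$, since then $H(C|Z)\ge g$. Subtracting it from $I(Z;T)=g+\lambda-d$ proves (4).

Apply (4) to $C=[\ell]_y$, where $y\le1$ is maximal with $H([v]_y|Z)=0$. The left side is $H(C)\ge\lambda y$, so $y=0$. Thus every extremal configuration is broad.

### Step 2. Normalization

Permute coordinates so that $H([v_1]_y|Z)>0$ for all $y>0$. Let $T'$ be a copy of $T$ over $Z$. Then $|v_1-v_1'|\gtrapprox1$. Write $\ell_i=(p_i,v_i)$ and $\theta=(v_2-v_2')/(v_1-v_1')$. Both lines pass near $(x,t)$, so
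$$|(\ell_2-\theta\ell_1)-(\ell_2'-\theta\ell_1')|\lessapprox\delta.\tag{5}$$

Let $c\in[0,1]$ be maximal such that each of $T,T'$ determines $[\theta]_c$. By (5), each of them determines
$$\Pi=([\theta]_c,[\ell_2-\theta\ell_1]_c).$$
So does $Z$, since $H(\Pi|Z)\le I(T;T'|Z)=0$.

Condition on $\Pi$. For both $(Z,T)$ and $(Z,T')$, this preserves (F), (S$_g$) and broadness, and does not increase the mutual information. So both remain extremal. We also still have
$$I(T;T'|Z)=0,\qquad H([v_1]_y|Z)=H([v_1']_y|Z)>0\quad(y>0).\tag{6}$$
From now on we may exchange $T$ and $T'$.

Subtracting a fixed affine function of $(x_1,t)$ from $x_2$, we may assume $|\theta|,|\ell_2|,|\ell_2'|\lessapprox\delta^c$. Put
$$Y=1-c,\qquad\tilde x=(x_1,\delta^{-c}x_2),\qquad\tilde\ell=(\ell_1,\delta^{-c}\ell_2),\qquad\tilde\theta=\delta^{-c}\theta.$$
Write $\tilde p,\tilde v\in\mathbb R^2$ for the intercept and velocity of $\tilde\ell$, and use the same notation for $T'$. All these quantities are $\lessapprox1$, and $|\tilde x-\tilde p-t\tilde v|\lessapprox\delta^Y$.

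### Step 3. Reduction of dimension

We claim that there is no bounded deterministic sequence $\kappa$ for which
$$H([v_1]_y|Z,C)>0\ \text{ for all }y>0,\qquad\text{where }C=[\ell_2-\kappa\ell_1]_1.\tag{7}$$

Otherwise, condition on $C$ and delete the second coordinate. The result is a broad configuration in dimension $n-1$. It satisfies (S$_{g-H(C|Z)}$), because $v_2$ is now an affine function of $v_1$ up to $O(\delta)$. By induction, $I(Z;T|C)\ge g-H(C|Z)+\lambda$. Lemma 5(a), applied to the coordinate $x_2-\kappa x_1$, gives $I(Z;C)\ge H(C|Z)$. So $I(Z;T)\ge g+\lambda$, a contradiction.

Taking $\kappa=0$ shows that $c<1$, so $Y>0$. Define
$$\mu(y)=H([\tilde v]_y|Z),\qquad\sigma=\inf_{0<y\le Y}\mu(y)/y.$$

Next we show that $\sigma\le1$, using Kaufman's proof of Marstrand's projection theorem. Suppose $\sigma>1$. Let $(Z'',T'')$ be an independent sample of $(Z,T)$, and put $\pi_\gamma w=w_2-\gamma w_1$. For $r\ge\delta^Y$ we have $\mathbb P(Z=z,\tilde v\in B_r)\lessapprox\delta^{H(Z)}r^\sigma$. Summing over dyadic distances gives
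$$\int_0^1\mathbb P\big(Z=Z'',\ |\tilde v-\tilde v''|\le r,\ |\pi_\gamma(\tilde v-\tilde v'')|\le\delta^Y\big)\,d\gamma\lessapprox\delta^{H(Z)+Y}r^{\sigma-1}.$$

Fix $\gamma$ for which the integrand obeys this bound for all dyadic $r\in[\delta^Y,4]$, and put $U=[\pi_\gamma\tilde v]_Y$. A collision probability is at least the reciprocal of the number of values, so
$$H([\tilde v]_y,U|Z)\ge Y+(\sigma-1)y\qquad(0<y\le Y).$$
Now $H(U)\le Y$, and $(U,[v_1]_y)$ determines $[\tilde v]_y$. Therefore $H([v_1]_y|Z,U)\ge(\sigma-1)y$. This is (7) with $\kappa=\gamma\delta^c$, a contradiction. So $\sigma\le1$.

For $0<y\le Y$, let $y'\in[0,1]$ be maximal such that $(Z,[\tilde v]_y)$ determines $[v]_{y'}$. Put $C_y=([\tilde\ell]_y,[\ell]_{y'})$. Then $H(C_y|Z)=\mu(y)$, and (4) gives
$$I(Z;C_y)\le\mu(y)+(\lambda-d)y'.\tag{8}$$
We contradict (8) in each of two cases.

### Step 4. The case $H([\tilde\theta]_y|Z)>0$ for all $y>0$

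Here we use a form of Wolff's hairbrush argument [W1]. Exchange $T,T'$ if necessary so that $T$ has the smaller value of $\sigma$. Fix $0<\eta<\min(d,\lambda)$, and choose $y\in(0,Y]$ with $\mu(y)\le(\sigma+\eta)y$. Put
$$C=C_y,\qquad\bar y=\max(y,y'),\qquad\Theta=[\tilde\theta]_y,\qquad\Delta=I(Z;\Theta|T').$$
Lemma 7, applied conditionally on $Z$, gives $H(\Theta|Z,T')\ge\sigma y$. Thus $H(\Theta|T')\ge\sigma y+\Delta$.

Let $Z^*$ be a copy of $Z$ over $C$. Then
$$I(Z;C)=I(Z^*;C,T',\Theta)\ge I(Z^*;\Theta|T')+I(Z^*;C|T',\Theta).\tag{9}$$
We have $|t^*-t|\gtrapprox1$ and
$$\tilde x^*-\tilde p'-t^*\tilde v'=(t^*-t)(\tilde v-\tilde v')+O(\delta^{y-o(1)}).$$
So $(Z^*,T')$ determines $\Theta$, and the first term on the right of (9) is at least $\sigma y+\Delta$.

For the second term, condition on $(T',\Theta)$. The first coordinate makes $(Z^*,C)$ a configuration in dimension 1 at scale $\delta^{\bar y}$. It satisfies (F), because
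$$H([t^*]_u|C,T',\Theta)=H([t]_u|C)\ge\lambda u.$$
Since $([\ell_1]_u,T')$ determines $[t]_u$, we also have
$$H([\ell_1]_u|T',\Theta)\ge H([t]_u|T',\Theta)\ge\lambda u-\Delta.$$
By Lemma 6(c), the second term is at least $\lambda\bar y-\Delta$.

Hence $I(Z;C)\ge\sigma y+\lambda\bar y$. Together with (8), this gives $(\lambda-\eta)\bar y\le(\lambda-d)y'$, which is false.

### Step 5. The case where $Z$ determines $[\tilde\theta]_{y_0}$ for some $y_0\in(0,Y]$

By (5), each of $(Z,T)$ and $(Z,T')$ determines the plane
$$\tilde\Pi=([\tilde\theta]_{y_0},[\tilde\ell_2-\tilde\theta\ell_1]_{y_0}).$$
By (6), so does $Z$ alone. It follows that
$$\mu(y)=H([v_1]_y|Z)=H([v_1']_y|Z)\qquad(y\le y_0).$$
Let $y\in(0,y_0)$ be the largest solution of $\mu(y)=\mu(y_0)/2$. Then $\mu(u)>\mu(y)$ for $u>y$, so $y'\le y$.

By the maximality of $c$, after exchanging $T,T'$ if necessary, we have $H([\tilde\theta]_u|T')>0$ for all $u>0$. So the plane turns as the point moves along $T'$.

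Let $(Z^*,T^*)$ be a copy of $(Z,T)$ over $T'$, and let $\tilde\theta^*$ be the slope of $\tilde v^*-\tilde v'$. By separation,
$$|t^*-t|\gtrapprox1,\qquad|\tilde\theta^*-\tilde\theta|\gtrapprox1.$$
Consider the affine function
$$q(\tau)=\pi_{\tilde\theta}\big(\tilde p^*-\tilde p'+\tau(\tilde v^*-\tilde v')\big).$$
Its slope $(\tilde\theta^*-\tilde\theta)(v_1^*-v_1')$ has size $\gtrapprox1$, and $|q(t^*)|\lessapprox\delta^Y$. Since $Z$ determines $\tilde\Pi$, the pair $(Z,[\tilde\ell^*]_y)$ determines the coefficients of $q$ at scale $\delta^y$. This pair therefore determines $[t^*]_y$, and hence $W=[(x_1^*,t^*)]_y$.

The variable $Z^*$ also determines $W$. Moreover $I(Z;T^*|Z^*)=0$, by (6) and the construction of the copy. So
$$I(Z;C_y)\ge I(Z^*;[\tilde\ell^*]_y)\ge I(Z^*;[\tilde\ell^*]_y|Z)\ge H(W|Z).$$

Finally, $(Z,W)$ determines $[v_1']_y$, since it gives two separated points on $\ell_1'$. Hence
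$$H(W|Z)\ge H([v_1']_y|Z)+H([t^*]_y|Z,T')\ge\mu(y)+\lambda y.$$
This contradicts (8), because $y'\le y$. Theorem 4 is proved. ∎

## 5. Proof of the estimate in Theorem 1

After cutting $\Sigma$ into small pieces, it suffices to treat
$$u(x,t)=\int e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi,\qquad\operatorname{supp}f\subset[0,1)^n,\quad\|f\|_2=1,$$
where $\phi$ is smooth and uniformly convex on $\mathbb R^n$. Put $\lambda=(2\alpha-n)/3$. For $\lambda\ge1$, (2) follows from Plancherel's theorem. The case $\lambda=0$ follows by increasing $\alpha$ slightly. So assume $0<\lambda<1$.

Suppose (2) fails. Then there is $\varepsilon>0$ with the following property. For every small $\eta>0$, with $J=\lceil n/\eta^2\rceil$, there are arbitrarily large integers $K$ and corresponding $f,\nu$ such that
$$\int_{B_R}|u|^2d\nu\ge R^{\lambda+\varepsilon},\qquad R=K^{2J}.$$
Note that $K\le R^\eta$. Until §5.4 we keep $\eta$ fixed. We write $A\preceq B$ for $A\le K^{o(1)}B$ as $K\to\infty$, and $A\asymp B$ for $A\preceq B\preceq A$. Constants in $O(\eta)$ depend only on $n$.

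### 5.1. Boxes and decoupling

A *cap of level $j$* is a grid cube $\tau\subset[0,1)^n$ of side $K^{-j}$, with centre $\xi_\tau$. Put $v_\tau=-\nabla\phi(\xi_\tau)$, and let $u_\tau$ be the solution with $f1_\tau$ in place of $f$.

In the coordinates $(x-tv_\tau,t)$, tile space-time by *boxes* of width $K^j$ and duration $K^{2j}$. Group the boxes into *blocks* of width $K^{j+2}$ and duration $K^{2j+2}$. Boxes and blocks are labelled by their cap.

Fix a Schwartz function $\psi$ with compact Fourier support whose integer translates sum to 1. Let $A_b$ map the box $b$ affinely onto the unit cube. Put
$$u_b=u_\tau\cdot(\psi\circ A_b),\qquad\chi_b=(1+|A_b(\cdot)|)^{-10n}.$$
Then $u_\tau=\sum_bu_b$, and each $u_b$ has Fourier support in
$$\Omega_\tau=\{(\xi,\omega):|\xi-\xi_\tau|\lesssim K^{-j},\ |\omega-\phi(\xi)|\lesssim K^{-2j}\}.$$

Let $b^*$ be the dilate of $b$ by a factor $K^{o(1)}$, chosen so that $|\psi\circ A_b|\lesssim_NK^{-N}\chi_b$ outside $b^*$ for every $N$. Put $h(b)=\sup_{b^*}|u_\tau|\le1$. Then $|u_b|\lesssim_N(h(b)+K^{-N})\chi_b$.

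If $F$ has Fourier support in $\Omega_\tau$, convolution with a reproducing kernel gives $\sup_{b^*}|F|^p\preceq|b|^{-1}\int|F|^p\chi_b$. Summing over boxes of $\tau$ gives
$$\sum_b\sup_{b^*}|F|^6\preceq K^{-(n+2)j}\|F\|_6^6,\qquad{\sum_b}'\sup_{b^*}|F|^2\preceq K^{-nj}\sup_t\|F(\cdot,t)\|_2^2,\tag{10}$$
where $\sum'$ runs over the boxes with one given time interval.

Let $\mathcal E$ be a $K^{-1}$-net in $S^{n-1}$ of size $O(K^{n-1})$. For $e\in\mathcal E$, tile $\mathbb R^n$ by *$e$-columns*: infinite prisms parallel to $e$ whose cross-sections are cubes of side $K^{-j-1}$. Let $\Xi$ be a set of caps of level $j+1$ inside $\tau$. Define $m(\Xi)$ as the minimum, over $e\in\mathcal E$, of the number of $e$-columns meeting $\{v_{\tau'}:\tau'\in\Xi\}$. Then $m(\Xi)\lesssim K^{n-1}$.

We use planar decoupling [BD] in the following form. Let $\Phi$ be smooth with $\Phi''\sim1$ on a bounded interval. Let $F_I$ have Fourier support within $O(\rho^2)$ of the graph of $\Phi$ over $I$, for boundedly overlapping intervals $I$ of length $\sim\rho$. Then
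$$\Big\|\sum F_I\Big\|_6\le C_\epsilon\rho^{-\epsilon}\Big(\sum\|F_I\|_6^2\Big)^{1/2},$$
uniformly for $\Phi$ bounded in $C^3$.

**Lemma 8.** *Let $j\ge1$, and let $F_{\tau'}$ have Fourier support in $\Omega_{\tau'}$ for $\tau'\in\Xi$. Then*
$$\Big\|\sum_{\tau'\in\Xi}F_{\tau'}\Big\|_6\preceq m(\Xi)^{1/3}\Big(\sum_{\tau'\in\Xi}\|F_{\tau'}\|_6^2\Big)^{1/2}.$$

*Proof.* Group the caps into $m=m(\Xi)$ parallel columns. Near $\tau$, the map $\nabla\phi$ is affine up to $O(K^{-2j})=O(K^{-j-1})$. So the column sums have spatial frequencies in boundedly overlapping parallel prisms. Use smooth projections onto these prisms, and interpolate between $L^2$, with constant $O(1)$, and $L^\infty$, with constant $O(m^{1/2})$. This decouples the columns in $L^6$ with constant $O(m^{1/3})$.

Now fix a column. Rotate so that $e=e_1$, and write $\xi=(\xi_1,\xi')$. On its Fourier support, $\nabla_{\xi'}\phi=\zeta+O(K^{-j-1})$ for a fixed $\zeta$. Put
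$$\Phi(\xi_1)=\min_{\xi'}\big(\phi(\xi_1,\xi')-\zeta\cdot\xi'\big).$$
By uniform convexity, $\xi'$ lies within $O(K^{-j-1})$ of the minimizer, which is a smooth function of $\xi_1$. Hence the caps have boundedly overlapping $\xi_1$-projections, and
$$\omega-\zeta\cdot\xi'=\Phi(\xi_1)+O(K^{-2j-2}).$$
Also $\Phi''\sim1$, since it is a Schur complement of $D^2\phi$. Apply planar decoupling in the variables $(\xi_1,\omega-\zeta\cdot\xi')$ and integrate in the remaining variables. ∎

### 5.2. The iteration

By pigeonholing, there is a set $\mathcal W_0$ of level-0 boxes meeting $B_R$, with $\nu(b)\sim\nu_0$ and $h(b)\ge h_0$, such that
$$R^{\lambda+\varepsilon}\preceq\nu_0|\mathcal W_0|h_0^2,\qquad R^{-O(1)}\le\nu_0,h_0\lesssim1.\tag{11}$$

Suppose we have a set $\mathcal W_j$ of level-$j$ boxes with $h(b)\ge h_j\ge K^{-O_\eta(1)}$. We construct $\mathcal W_{j+1}$.

Fix a block $B$ with cap $\tau$, and let $B^*=\bigcup_{b\subset B}b^*$. On $B^*$, up to an error much smaller than $h_j$, we have $u_\tau=\sum u_{b'}$. The sum runs over the level-$(j+1)$ boxes $b'$ whose caps lie in $\tau$ and which satisfy $b'^*\cap B^*\ne\emptyset$ and $h(b')\ge K^{-2n}h_j$. Each $b'$ occurs for $\preceq1$ blocks.

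Sort these boxes by the dyadic size of $h(b')$. Within each class, sort by the dyadic number of boxes sharing a cap. This gives $\preceq1$ families.

Split each family further, as follows. If $\Xi_0$ is its set of caps, remove a nonempty subset $\Xi$ maximizing $|\Xi|/m(\Xi)^\eta$, and repeat with the remaining caps. Each step removes a proportion $\gtrsim K^{-(n-1)\eta}$ of the caps. The boxes belonging to a removed set form a *bundle*. Each block has $\preceq K^{(n-1)\eta}$ bundles.

For a bundle with cap set $\Xi$, let $q_e(\tau')$ be the proportion of $\Xi$ lying in the same $e$-column as $\tau'$. The set $\{q_e\ge\beta\}$ meets at most $1/\beta$ columns. By maximality, its proportion in $\Xi$ is at most $(\beta m(\Xi))^{-\eta}$. Summing over dyadic $\beta$ gives
$$\frac1{|\Xi|}\sum_{\tau'\in\Xi}\big(m(\Xi)q_e(\tau')\big)^\eta\preceq1\qquad(e\in\mathcal E).\tag{12}$$

Put $a_j=K^{-n\eta}h_j$ and $F_{\mathcal B}=\sum_{b'\in\mathcal B}u_{b'}$. Assign each $b\in\mathcal W_j$ to a bundle $\mathcal B$ of its block with $\sup_{b^*}|F_{\mathcal B}|\ge a_j$. By pigeonholing, we retain bundles that receive a proportion $\succeq1$ of $\mathcal W_j$ and share the following parameters up to constant factors:

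* $U_j$ boxes of $\mathcal W_j$ are assigned to the bundle;
* the bundle has $M_j$ caps and $V_j$ boxes;
* $m(\Xi)\sim m_j$;
* its boxes satisfy $h_{j+1}\le h(b')<2h_{j+1}$.

Let $\mathcal W_{j+1}$ be the union of the retained bundles. Each box lies in $\preceq1$ bundles, so
$$|\mathcal W_{j+1}|\asymp|\mathcal W_j|V_j/U_j.\tag{13}$$

Define
$$D_j=\frac{U_ja_j^2}{K^nV_jh_{j+1}^2},\qquad G_j=\frac{a_j^2}{M_jh_{j+1}^2}.$$
The triangle inequality, orthogonality at fixed time, and Lemma 8 (for $j\ge1$) give, respectively,
$$\|F_{\mathcal B}\|_\infty\preceq M_jh_{j+1},\qquad\sup_t\|F_{\mathcal B}(\cdot,t)\|_2^2\preceq V_jh_{j+1}^2K^{n(j+1)},$$
$$\|F_{\mathcal B}\|_6^6\preceq m_j^2M_j^2V_jh_{j+1}^6K^{(n+2)(j+1)}.$$
With (10), these yield three facts.

* **(i)** $G_j\preceq M_j$.
* **(ii)** Of the boxes assigned to a bundle, $\preceq U_j/D_j$ have any given time interval. In particular $D_j\preceq K^2$.
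* **(iii)** $G_j\preceq m_jKD_j^{-1/2}$ for $j\ge1$. For $j=0$, this holds with an extra factor $K^n$, by (i) and (ii).

By (13), for every $k\le J$,
$$\prod_{j<k}D_j=R^{O(\eta)}\frac{|\mathcal W_0|h_0^2}{|\mathcal W_k|h_k^2K^{nk}}=R^{O(\eta)}\frac{|\mathcal W_0|}{|\mathcal W_k|K^{nk}}\prod_{j<k}G_jM_j.\tag{14}$$

The boxes of $\mathcal W_J$ use $\preceq1$ time intervals. So (10) and Plancherel's theorem give $|\mathcal W_J|h_J^2K^{nJ}\preceq1$. By (11) and (14),
$$\nu_0\prod_{j<J}D_j\ge R^{\lambda+\varepsilon-O(\eta)}.$$

Choose $k\le J$ maximizing $\prod_{j<k}(D_jK^{-2\lambda})$. Put $r=K^{2k}$ and $\delta=K^{-k}$. For small $\eta$,
$$\nu_0\prod_{j<k}D_j\ge r^\lambda R^{\varepsilon/2},\qquad\prod_{j\le i<k}D_i\ge K^{2\lambda(k-j)}\quad(0\le j\le k).\tag{15}$$
By (ii), $r\succeq R^{\varepsilon/2}$.

### 5.3. A random point on a random tube

Choose $b_0\in\mathcal W_0$ uniformly. If $b_j$ is assigned to a retained bundle, choose $b_{j+1}$ uniformly from that bundle. Otherwise stop. Call the path *complete* if it reaches level $k$. Let $\tau_j$ be the cap of $b_j$, and let $t_j$ be the time of its centre.

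By (13), each complete path has probability
$$\asymp|\mathcal W_0|^{-1}\prod_{j<k}V_j^{-1}\asymp|\mathcal W_k|^{-1}\prod_{j<k}U_j^{-1}.$$
Each box in $\mathcal W_k$ ends $\asymp\prod_{j<k}U_j$ complete paths. So the path is complete with probability $\succeq1$.

Consecutive centres differ by $\preceq K^{2j+2}$ in time and by $\preceq K^{j+2}$ in the coordinate $x-tv_{\tau_k}$. Hence $|t_j-t_0|\preceq K^{2j}$, and $b_0$ lies within $\preceq K^{k+1}$ of the axis of $b_k$.

**Times.** Let $I$ be an interval of length $K^{2j}$. If $t_0\in I$, then for each $i\ge j$ there are $\preceq1$ possibilities for the time interval of $b_i$. Count paths backwards from $b_k$, using (ii) and (15). This gives
$$\mathbb P(b_k=b,\ t_0\in I)\preceq|\mathcal W_k|^{-1}\prod_{j\le i<k}D_i^{-1}\le|\mathcal W_k|^{-1}(|I|/r)^\lambda.\tag{16}$$

**Directions.** Let $q_{i,e}=q_e(\tau_{i+1})$, computed in the bundle used at step $i$. Call a complete path *good* if
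$$\prod_{j\le i<k}m_iq_{i,e}\le R^\eta\qquad\text{for all }j\le k\text{ and }e\in\mathcal E.$$
Given the past, $\tau_{i+1}$ is uniform on the caps of its bundle up to a constant factor. By (12) and Markov's inequality, the complete paths that are not good have total probability $\preceq K^{n-1}R^{-\eta^2}\le K^{-n}$. So good paths have probability $\succeq1$.

Let $S$ be the $\delta$-neighbourhood of a segment of length $\rho=K^{-j}$. Choose $e\in\mathcal E$ within $K^{-1}$ of its direction, and suppose $v_{\tau_k}\in S$.

For $i<j$, there are $O(1)$ choices of $\tau_{i+1}$. These have conditional probability $O(1/M_i)$.

For $i\ge j$, the point $v_{\tau_{i+1}}$ is within $O(K^{-i-1})$ of $S\cap B(v_{\tau_i},O(K^{-i}))$. Given the past, it therefore lies in one of $O(1)$ specified $e$-columns. The conditional expectation of $q_{i,e}^{-1}$ times the indicator of this event is $O(1)$.

Multiplying these bounds and using the definition of a good path, we get
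$$\mathbb P(\text{good},\ v_{\tau_k}\in S\mid b_0)\preceq R^\eta\prod_{i<j}M_i^{-1}\prod_{j\le i<k}m_i^{-1}.$$
Put $G=\prod_{i<k}G_i$. Use (i) for $i<j$, and use (iii) and (15) for $i\ge j$. We obtain
$$\mathbb P(\text{good},\ v_{\tau_k}\in S\mid b_0)\le R^{O(\eta)}G^{-1}(\rho/\delta)^{1-\lambda}.\tag{17}$$

Both (16) and (17) extend to intermediate lengths at a cost of $R^{O(\eta)}$. Finally, $b_k$ determines all the earlier caps, so
$$\mathbb P(b_k=b\mid b_0)\preceq\prod_{j<k}M_j^{-1}.\tag{18}$$

### 5.4. The contradiction

Let $\eta\to0$, choosing $K$ sufficiently large for each $\eta$. Since $r\succeq R^{\varepsilon/2}$, we have $\delta\to0$, and every loss above is $\delta^{-o(1)}$. By (i), (14) and (15), $R^{-O(1)}\le G\le R^{O(1)}$. Pass to a subsequence along which
$$G=\delta^{-g+o(1)},\qquad\nu_0=\delta^{\gamma+o(1)}.$$

Condition on the path being good, and put $Z=b_0$ and $T=b_k$. These variables are flat, with $|\mathcal W_0|=\delta^{-H(Z)+o(1)}$ and $|\mathcal W_k|=\delta^{-H(T)+o(1)}$. By (18), $\prod_{j<k}M_j\lessapprox\delta^{-H(T|Z)}$. As $r=\delta^{-2}\le R$, (14) and (15) give
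$$2\lambda+\varepsilon\le H(Z)-H(T)+H(T|Z)+g-n-\gamma=H(Z|T)+g-n-\gamma.\tag{19}$$

Each of $Z,T$ determines the grid cube of side $r$ containing the centre of $b_0$. Condition on this cube, which does not change $H(Z|T)$, and rescale it to the unit cube. The centre of $b_0$ and the axis of $b_k$ now form a configuration at scale $\delta$, with $v=v_{\tau_k}$. It satisfies (F) by (16) and (S$_g$) by (17).

To obtain (L), let $y\in[0,1]$ minimize $H([\ell]_y)-\lambda y$, and put $C=[\ell]_y$. Then $H(C)\le\lambda y$, so $H(C|Z)\le\lambda y/2$ by Lemma 5(a). After zooming in on $C$, condition (L) holds by minimality. Theorem 4 gives
$$I(Z;T|C)\ge g-\tfrac12\lambda y+\lambda(1-y).\tag{20}$$
For $y=1$, (20) holds simply because $g\le H(C|Z)$.

Given $C$, the box $b_0$ lies in a tube of length $\lessapprox r$ and width $\lessapprox\delta^yr$. This tube is covered by $\lessapprox\delta^{-y}$ balls of radius $\delta^{y-2}$. Each box has measure $\sim\nu_0$, so (1) gives
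$$H(Z|C)\le\gamma+2\alpha-(\alpha-1)y.\tag{21}$$

Since $H(Z|T)=H(Z|C)-I(Z;T|C)$, inequalities (19)–(21) yield
$$2\lambda+\varepsilon\le2\alpha-n-\lambda+\big(\tfrac32\lambda-\alpha+1\big)y=2\lambda+\big(1-\tfrac n2\big)y\le2\lambda.$$
This contradiction proves (2). ∎

## 6. Sharpness and the corollaries

**Sharpness in Theorem 1.** This example is from [D]. Let $n=2$, $1\le\alpha\le2$, $\lambda=2(\alpha-1)/3$ and $N=R^{(1-\lambda)/2}$. Let $f$ be the indicator of
$$\big((N^{-1}\mathbb Z\cap[0,\tfrac12])+[0,R^{-1}]\big)\times[0,R^{-1/2}].$$
For a small constant $c>0$, let $X$ be the set of $(x_1,x_2,t)$ with
$$|x_1|,|t|\le cR,\quad|x_2|\le cR^{1/2},\quad\operatorname{dist}(x_1,2\pi N\mathbb Z)\le c,\quad\operatorname{dist}(t,2\pi N^2\mathbb Z)\le c.$$

On $X$, the phase $x\cdot\xi+t|\xi|^2$ is within $O(c)$ of $2\pi\mathbb Z$. So $|u|^2\gtrsim NR^{-3/2}\|f\|_2^2$ there. Since $|X|\sim R^{5/2}N^{-3}$, we get $\int_X|u|^2\gtrsim R^\lambda\|f\|_2^2$.

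For $1\le r\le R$,
$$|X\cap B(z,r)|\lesssim\max(1,r/N)\max(1,r/N^2)\min(r,R^{1/2}).$$
The logarithm of the right side is convex in $\log r$ on each side of $R^{1/2}$. At $r=1,R^{1/2},R$, the right side equals $1$, $\max(R^{(1+\lambda)/2},R^{3\lambda/2})\le R^{\alpha/2}$ and $R^\alpha$, respectively. So a constant multiple of Lebesgue measure on $X$ satisfies (1). ∎

**Proof of Corollary 2.** Apply Theorem 1 to $R^\alpha$ times the image of $\mu$ under $z\mapsto Rz$. Duality and the Cauchy–Schwarz inequality give
$$\int_\Sigma|\hat\mu(R\xi)|^2d\sigma\lesssim R^{\lambda-\alpha+\varepsilon}\|\mu\|,$$
and $\alpha-\lambda=(\alpha+n)/3$. For $\mathbb P^2$, the matching upper bound is [D, Theorem 1.2]. The other two ranges are in [M, D+, D]. ∎

**Proof of Corollary 3.** Let $n/2\le\alpha\le n$, and let $\mu$ be a measure on a unit ball of $\mathbb R^n$ with $\mu(B(x,r))\le r^\alpha$. Let $\hat f$ be supported where $|\xi|\sim R$, and let $t(x)\in[0,1]$ be measurable. Then $R^\alpha$ times the image of $\mu$ under $x\mapsto(Rx,R^at(x))$ satisfies (1).

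Split the rescaled time axis into intervals of length $R$. Theorem 1 applies on each interval. Between intervals separated by a large multiple of $R$, the $TT^*$ kernel is $O_N(|t-t'|^{-N})$ by nonstationary phase. Schur's test therefore combines the intervals with only a constant loss. Undoing the scaling gives
$$\int\sup_{0\le t\le1}|e^{it(-\Delta)^{a/2}}f|^2d\mu\lesssim R^{n-\alpha+\lambda+\varepsilon}\|f\|_2^2=R^{(2n-\alpha)/3+\varepsilon}\|f\|_2^2.$$

Now let $f\in H^s$ with $s>(2n-\alpha)/6$. Summing over dyadic $R$ shows that, for $\mu$-almost every $x$, the Littlewood–Paley series of the solution converges uniformly in $t\in[0,1]$. Its sum is then continuous at $t=0$. Frostman's lemma gives $\alpha_{n,a}(s)\le2n-6s$ for $s\le n/4$.

Conversely, [LP] shows that for $1<\alpha\le2$ and $s<\frac13+\frac{2-\alpha}6$, some $f\in H^s(\mathbb R^2)$ has a Schrödinger divergence set of dimension at least $\alpha$. Hence $\alpha_{2,2}(s)\ge4-6s$ for $1/3\le s<1/2$. The endpoint value $\alpha_{2,2}(1/2)=1$ is known [BBCR]. ∎
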